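\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Hodge numbers and derived equivalences]
{On Hodge numbers and derived equivalences in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $k$ be an algebraically closed field of characteristic $p>0$.
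  We study how the Hodge numbers of a smooth projective variety over
  $k$ can change under a derived equivalence.  In every dimension and
  for every $p$, we realize every change that respects connectedness,
  Serre duality, the sums $\sum_{i-j=m}h^{i,j}$, and the Euler
  characteristics $\chi(\Omega^i)$.  In particular, the theorem of
  Popa and Schnell on Hodge numbers of threefolds fails in every
  positive characteristic.  For threefolds in odd characteristic, we
  determine exactly which changes occur.  The construction uses
  twisted families of supersingular abelian surfaces and quotients of
  Fermat curves.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic
$p>0$, and varieties are smooth, projective, and connected.  Two
varieties $X$ and $X'$ are \emph{derived equivalent} if there is a
$k$-linear exact equivalence between their bounded derived categories
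of coherent sheaves.  They then have the same dimension $n$.  A basic
problem is to compare their Hodge numbers
$h^{i,j}=\dim_kH^j(\Omega^i)$.

In characteristic zero, a conjecture going back to Kontsevich predicts
that the Hodge numbers agree.  Popa and Schnell \cite{PS11} proved
this for $h^{1,0}=h^{0,1}$ in all dimensions and deduced the
conjecture for threefolds.  In characteristic $p$, Antieau and Bragg
\cite{AnB22} proved that the Hodge numbers of surfaces, and the Euler
characteristics $\chi(\Omega^i)$ of threefolds, are derived
invariants.  In the other direction, Addington and Bragg \cite{AdB23}
found derived equivalent Calabi--Yau threefolds in characteristic $3$
with different Hodge numbers.  In an appendix to their paper, Petrov
showed that $h^{0,3}$ can change in any positive characteristic, using
varieties of higher dimension.  These results leave open whether the
Hodge numbers of threefolds are derived invariants when $p\ne3$ and,
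more generally, which changes of Hodge numbers are possible.

Our main result, Theorem~\ref{thm:main}, is the following.  Suppose
$(d_{ij})_{0\le i,j\le n}$ is any array of integers such that
\begin{gather}
  d_{00}=0\quad\text{and}\quad d_{ij}=d_{n-i,n-j}
    \quad\text{for all $i,j$},\label{eq:serre}\\
  \sum_{i-j=m}d_{ij}=0\quad\text{for all $m$},\label{eq:hh}\\
  \sum_j(-1)^jd_{ij}=0\quad\text{for all $i$}.\label{eq:chi}
\end{gather}
Then, whatever the value of $p$, there are derived equivalent
varieties $X$ and $X'$ of dimension $n$ over $k$ with
$h^{i,j}(X)-h^{i,j}(X')=d_{ij}$ for all $i$ and $j$.  These arrays form
a lattice which is zero for $n\le2$ and has rank $\binom n2-1$ for
$n\ge3$.

The theorem has three consequences.  First, it settles the problem for
threefolds.  Their Hodge numbers are not derived invariants in any
positive characteristic, and for odd $p$ the three conditions above
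are necessary as well as sufficient (Theorem~\ref{thm:three}).  Thus
$h^{0,1}$ and $h^{1,0}$ can change by arbitrary, independent amounts,
and these two amounts determine the rest.

Second, for $n\ge4$, the only Hodge numbers which are derived
invariants are the four at the corners of the Hodge diamond
(Corollary~\ref{cor:single}).  Third, in every dimension, a linear
combination of Hodge numbers which is a derived invariant must be a
combination of $h^{0,0}$, the sums $\sum_{i-j=m}h^{i,j}$, and the
$\chi(\Omega^i)$ (Corollary~\ref{cor:linear}).  We do not decide
whether \eqref{eq:chi} is necessary when $n\ge4$, nor whether
\eqref{eq:hh} is necessary when $n>p$.

As in \cite{Sch12} and \cite{AdB23}, we compare a fibration in abelian
surfaces with its dual.  Ours comes from dividing a product of
supersingular elliptic curves by a moving copy of $\alpha_p$, which is
a construction of Moret-Bailly \cite{MB81}.  The new step is to twist
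one of the two elliptic curves first.  The Lie algebras of the
resulting abelian scheme and of its dual are then sums of line bundles
which have the same degrees but differ by torsion.  On a suitable
cover of the base curve, these line bundles have different numbers of
sections, and the differences can be prescribed.  In higher dimension,
eigenspaces in the cohomology of Fermat quotient curves move these
differences to any desired position in the Hodge diamond.

In Section~\ref{s:review}, we fix notation and state the results we
quote.  In Section~\ref{s:lattice}, we find generators for the lattice
defined by \eqref{eq:serre}--\eqref{eq:chi}.  We construct the abelian
scheme in Section~\ref{s:family} and the auxiliary curves in
Section~\ref{s:curves}.  The main theorem is proved in
Section~\ref{s:general}, and Section~\ref{s:three} treats threefolds
and gives numerical examples.

\section{Hodge polynomials and derived categories}\label{s:review}
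In this section, we collect the facts about abelian schemes and
derived equivalences that are used later.

\subsection{Notation}
We write tensor products of line bundles multiplicatively, and we use
the same letter for a line bundle and its pull-backs.  For a line
bundle $N$ on a variety $Z$, put
\[h(Z;N)=\sum_{i,j}\dim_kH^j(Z,\Omega^i_Z\otimes N)\,x^iy^j\in\Z[x,y].\]
The \emph{Hodge polynomial} of $Z$ is $h(Z)=h(Z;\OO)$.  If a finite
abelian group $G$ of order prime to $p$ acts on $Z$ and
$\chi:G\to k^\times$ is a character, we define $h_\chi(Z)$ in the same
way using the $\chi$-eigenspaces of the groups $H^j(Z,\Omega^i_Z)$.

\subsection{Abelian schemes}
Let $T$ be a variety, let $\pi:A\to T$ be an abelian scheme of
relative dimension $g$, and let $\hat A$ be its dual.  The Lie
algebras $\Lie A$ and $\Lie\hat A$ are vector bundles of rank $g$ on
$T$, and there are isomorphisms
\begin{equation}\label{eq:abelian}
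  \Omega^1_{A/T}\cong\pi^*(\Lie A)^\vee\quad\text{and}\quad
  R^j\pi_*\OO_A\cong{\textstyle\bigwedge^j}\Lie\hat A;
\end{equation}
see \cite[\S\S2.5, 5.1]{BBM82}.  By Grothendieck duality,
$R^g\pi_*\OO_A$ is dual to $\pi_*\Omega^g_{A/T}$.  Hence
\begin{equation}\label{eq:det}
  \det\Lie\hat A\cong\det\Lie A.
\end{equation}

\begin{thm}[{Mukai \cite[Thm.~1.1]{Muk87}}]\label{thm:mukai}
  The Poincar\'e bundle on $A\times_T\hat A$ induces a derived
  equivalence between the total spaces $A$ and $\hat A$.
\end{thm}

The next statement lists the known constraints that we need.  It plays
no role in the construction.

\begin{thm}\label{thm:known}
  Let $X$ and $X'$ be derived equivalent varieties of dimension $n$
  over $k$.
  \begin{enumerate}
  \item We have $h^{n,0}(X)=h^{n,0}(X')$.
  \item If $n\le p$, then
    $\sum_{i-j=m}h^{i,j}(X)=\sum_{i-j=m}h^{i,j}(X')$ for all $m$.
  \item If $n\le3$, then $\chi(\Omega^i_X)=\chi(\Omega^i_{X'})$ for
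    all $i$.
  \end{enumerate}
\end{thm}

The canonical ring and Hochschild homology are derived invariants
\cite{Orl03}, \cite[\S6.1]{Huy06}.  The first fact gives (1).  The
second gives (2) when combined with the Hochschild--Kostant--Rosenberg
decomposition, which Antieau and Vezzosi \cite{AV20} proved for
$n\le p$.  Part (3) is the theorem of Antieau and Bragg \cite{AnB22}.

\section{Admissible polynomials}\label{s:lattice}
In this section, we solve the linear equations
\eqref{eq:serre}--\eqref{eq:chi} over $\Z$.

\subsection{A factorization}
Fix an integer $n\ge1$.

\begin{defn}
  A polynomial $D=\sum_{0\le i,j\le n}d_{ij}x^iy^j\in\Z[x,y]$ is
  \emph{admissible in dimension $n$} if its coefficients satisfy
  \eqref{eq:serre}, \eqref{eq:hh}, and \eqref{eq:chi}.
\end{defn}

Let $\Lambda_n$ be the group of polynomials $P\in\Z[x,y]$ such that
\begin{equation}\label{eq:anti}
  P(0,0)=0\quad\text{and}\quad
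  P(x,y)=-x^{n-1}y^{n-2}P(x^{-1},y^{-1}).
\end{equation}
The second condition forces $\deg_xP\le n-1$ and $\deg_yP\le n-2$.

\begin{lemma}\label{lemma:factor}
  The admissible polynomials in dimension $n$ are exactly the products
  $(1+y)(1-xy)P$ with $P\in\Lambda_n$.
\end{lemma}

\begin{proof}
  Conditions \eqref{eq:hh} and \eqref{eq:chi} say that
  $D(x,x^{-1})=0$ and $D(x,-1)=0$.  Equivalently, $D=(1+y)(1-xy)P$ for
  some $P\in\Z[x,y]$.  Condition \eqref{eq:serre} says that $D(0,0)=0$
  and $D(x,y)=x^ny^nD(x^{-1},y^{-1})$.  This becomes \eqref{eq:anti}
  because
  \[(1+y^{-1})(1-x^{-1}y^{-1})=-x^{-1}y^{-2}(1+y)(1-xy).\qedhere\]
\end{proof}

The symmetry in \eqref{eq:anti} exchanges the monomials of total
degree $s$ with those of total degree $2n-3-s$.  So an element of
$\Lambda_n$ is determined by the coefficients of the $x^iy^j$ with
$1\le i+j\le n-2$, and these may be chosen freely.  Thus $\Lambda_n=0$
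for $n\le2$, and $\Lambda_n$ has rank $\binom n2-1$ for $n\ge3$.

\subsection{Generators}
Suppose $n\ge3$ and put $r=n-3$.  For integers $a,b\ge0$ with
$a+b\le r$, define
\begin{gather*}
  m_{a,b}=x^ay^b(1+xy)^{r-a-b},\\
  U_{a,b}=y\,m_{a,b}-x^2\,m_{b,a},\qquad
  V_{a,b}=x\,m_{a,b}-xy\,m_{b,a}.
\end{gather*}

\begin{lemma}\label{lemma:generators}
  The polynomials $U_{a,b}$ and $V_{a,b}$ generate $\Lambda_n$.
\end{lemma}

\begin{proof}
  We have $x^ry^rm_{a,b}(x^{-1},y^{-1})=m_{b,a}(x,y)$, so $U_{a,b}$
  and $V_{a,b}$ satisfy \eqref{eq:anti}.  Modulo terms of total degree
  greater than $a+b+1$,
  \[U_{a,b}\equiv x^ay^{b+1}\quad\text{and}\quad
    V_{a,b}\equiv x^{a+1}y^b.\]
  Every monomial of total degree between $1$ and $r+1=n-2$ occurs in
  this way.  Given $P\in\Lambda_n$, we may therefore subtract integer
  multiples of the $U_{a,b}$ and $V_{a,b}$ to remove its terms of
  degree $1,2,\dots,n-2$ in turn.  What remains is zero.
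\end{proof}

\section{A family of abelian surfaces and its dual}\label{s:family}
In this section, we construct an abelian scheme over an elliptic
curve, and we compare its Hodge numbers with those of its dual after
an arbitrary finite base change.

\subsection{Construction}\label{ss:construction}
Put $e=2$ if $p$ is odd and $e=3$ if $p=2$.  In both cases, $e$
divides $p+1$.  Let $E$ be a supersingular elliptic curve over $k$.
The group $\mu_e$ acts on $E$, and it acts faithfully on $\Lie E$.
For odd $p$ we use $[-1]$, and for $p=2$ we use
$(z,w)\mapsto(\zeta z,w)$ on $w^2+w=z^3$.

Let $B$ be any elliptic curve over $k$, and let $B\to B_1=B^{(p)}$ be
its Frobenius morphism.  Choose a line bundle $\eta_1$ of order $e$ on
$B_1$.  Twisting $E$ by a $\mu_e$-torsor attached to $\eta_1$ gives an
elliptic scheme $E'\to B_1$ with $\Lie E'\cong\eta_1$.  Put
\[A_0=E\times_kE'.\]
This is a principally polarized abelian scheme over $B_1$.  Its Lie
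algebra is $\OO\oplus\eta_1$, and the $p$-th power map on it is zero
because $E$ is supersingular.

Choose a line bundle $L_1$ of degree $3$ on $B_1$ and put
$Q_1=L_1\eta_1$.  Since $e$ divides $p+1$,
\begin{equation}\label{eq:p+1}
  L_1^{p+1}\cong Q_1^{p+1}.
\end{equation}
Sections of $L_1$ and $Q_1$ with no common zero give an exact sequence
of vector bundles
\[0\to L_1^{-1}\to\Lie A_0\to Q_1\to0.\]
Under the correspondence between $p$-Lie algebras and group schemes of
height one \cite[Exp.~VII$_A$, \S7]{SGA3}, the subbundle $L_1^{-1}$ is
the Lie algebra of a finite flat subgroup $H\subset A_0$.  This
subgroup is killed by Frobenius and is locally isomorphic to
$\alpha_p$.  Define
\[A_1=A_0/H,\]
and let $\phi:A_0\to A_1$ be the quotient isogeny.

\begin{lemma}\label{lemma:lie}
  There are isomorphisms
  \[\Lie A_1\cong Q_1\oplus L_1^{-p}\quad\text{and}\quad
    \Lie\hat A_1\cong L_1\oplus Q_1^{-p}.\]
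\end{lemma}

\begin{proof}
  The relative Frobenius of $A_0$ factors as $\psi\phi$ for an isogeny
  $\psi:A_1\to A_0^{(p)}$, and then $\phi^{(p)}\psi$ is the relative
  Frobenius of $A_1$.  Frobenius has zero differential, so
  \[\Lie A_0\xrightarrow{\ d\phi\ }\Lie A_1\xrightarrow{\ d\psi\ }
    \Lie A_0^{(p)}\xrightarrow{\ d\phi^{(p)}\ }\Lie A_1^{(p)}\]
  is a complex of bundles of rank two.  On each geometric fiber,
  $\phi$, $\psi$, and $\phi^{(p)}$ are isogenies of degree $p$ between
  supersingular abelian surfaces, so they have kernel $\alpha_p$.
  Hence the three maps have rank one at every point, and the complex
  is exact at its two middle terms.  The kernel of $d\phi$ is
  $L_1^{-1}$, so its image is $Q_1$.  The kernel of $d\phi^{(p)}$ is
  the pull-back of $L_1^{-1}$ by the absolute Frobenius.  We obtain
  \begin{equation}\label{eq:ext1}
    0\to Q_1\to\Lie A_1\to L_1^{-p}\to0.
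  \end{equation}

  The kernel of the dual isogeny $\hat\phi:\hat A_1\to\hat A_0$ is the
  Cartier dual $H^D$, which is also locally isomorphic to $\alpha_p$.
  So $d\hat\phi$ has rank one everywhere, and $\Lie H^D$ is a line
  subbundle of $\Lie\hat A_1$.  Now $\Lie H^D$ is the sheaf of
  homomorphisms $H\to\G_a$, and differentiation maps this sheaf to
  $(\Lie H)^\vee=L_1$.  The map is an isomorphism, because over any
  base the homomorphisms $\alpha_p\to\G_a$ are the scalar multiples of
  the inclusion.  By \eqref{eq:det} and \eqref{eq:ext1}, the quotient
  of $\Lie\hat A_1$ by $L_1$ is $Q_1L_1^{-p-1}$, and this is
  $Q_1^{-p}$ by \eqref{eq:p+1}.  Thus
  \begin{equation}\label{eq:ext2}
    0\to L_1\to\Lie\hat A_1\to Q_1^{-p}\to0.
  \end{equation}

  The classes of \eqref{eq:ext1} and \eqref{eq:ext2} lie in
  $H^1(B_1,Q_1L_1^p)$ and $H^1(B_1,L_1Q_1^p)$.  Both groups vanish,
  since $B_1$ has genus one and these bundles have positive degree.
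\end{proof}

The analogue of Lemma~\ref{lemma:lie} for the untwisted family over
the projective line is due to Moret-Bailly \cite{MB81}.  See
\cite{RS22} for such families in higher dimension.

\subsection{Pull-back by Frobenius}\label{ss:pullback}
Let $A$, $L$, $Q$, and $\eta$ be the pull-backs of $A_1$, $L_1$,
$Q_1$, and $\eta_1$ to $B$.  Then $L$ and $Q=L\eta$ have degree $3p$.
The bundle $\eta$ still has order $e$, because $e$ is prime to $p$.
Lemma~\ref{lemma:lie} and \eqref{eq:p+1} remain true without the
subscripts.

The purpose of the pull-back is to split the cotangent bundle.  Let
$C\to B$ be a finite morphism from a smooth connected curve, and write
$\pi:A_C\to C$ for the base change of $A$.  Since
$A_C=A_1\times_{B_1}C$ and $C\to B_1$ has zero differential,
\begin{equation}\label{eq:split}
  \Omega^1_{A_C}\cong\pi^*\Omega^1_C\oplus\Omega^1_{A_C/C}.
\end{equation}
The same holds for $\hat A_C$.

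For a line bundle $\xi$ of degree zero on $B$ and $s\in\{1,p\}$, put
\[\delta_s(\xi)=h^0(C,L^s\xi)-h^0(C,Q^s\xi).\]

\begin{prop}\label{prop:difference}
  With this notation,
  \begin{multline*}
    h(A_C;\xi)-h(\hat A_C;\xi)\\
    =(1+y)(1-xy)\Bigl(y\,\delta_1(\xi)-x^2\,\delta_1(\xi^{-1})
    +x\,\delta_p(\xi)-xy\,\delta_p(\xi^{-1})\Bigr).
  \end{multline*}
\end{prop}

\begin{proof}
  Extend $N\mapsto h(C;N)$ linearly to the group ring of $\Pic B$ over
  $\Z[x,y]$.  Leray spectral sequences of coherent sheaves over a
  curve degenerate.  So \eqref{eq:abelian}, \eqref{eq:split},
  Lemma~\ref{lemma:lie}, and the projection formula give
  \[h(A_C;\xi)=h(C;\xi\Phi)\quad\text{and}\quad
    h(\hat A_C;\xi)=h(C;\xi\Phi'),\]
  where
  \begin{align*}
    \Phi&=(1+xQ^{-1})(1+xL^p)(1+yL)(1+yQ^{-p}),\\
    \Phi'&=(1+xL^{-1})(1+xQ^p)(1+yQ)(1+yL^{-p}).
  \end{align*}
  In the group ring, put
  \[\alpha=Q^{-1}+L^p,\quad\beta=L+Q^{-p},\quad
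    \alpha'=L^{-1}+Q^p,\quad\beta'=Q+L^{-p},\]
  and $\lambda=Q^{-1}L^p$.  By \eqref{eq:p+1}, we have
  $\lambda=L^{-1}Q^p$, $\alpha'=\lambda\beta$, and
  $\alpha=\lambda\beta'$.  Therefore
  \[\Phi=(1+x\alpha+x^2\lambda)(1+y\beta+y^2\lambda^{-1}),\]
  the same formula holds for $\Phi'$ with $\alpha'$ and $\beta'$, and
  $\alpha\beta=\alpha'\beta'$.  Subtracting,
  \begin{align}
    \Phi-\Phi'&=(1-xy)\bigl(x(\alpha-\alpha')+y(\beta-\beta')\bigr)
                \notag\\
    &=(1-xy)\bigl(y(L-Q)-x(L^{-1}-Q^{-1})
      +x(L^p-Q^p)-y(L^{-p}-Q^{-p})\bigr).\label{eq:Phi}
  \end{align}

  Suppose $N$ and $N'$ are line bundles of the same positive degree on
  $C$, and let $\delta=h^0(N)-h^0(N')$.  By Riemann--Roch,
  $h^1(N)-h^1(N')=\delta$ as well.  The bundles $\Omega^1_C\otimes N$
  and $\Omega^1_C\otimes N'$ have no $H^1$, so they have the same
  number of sections.  This gives the first of the formulas
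  \begin{align*}
    h(C;N)-h(C;N')&=(1+y)\,\delta,\\
    h(C;N^{-1})-h(C;N'^{-1})&=x(1+y)\,\delta,
  \end{align*}
  and the second follows by Serre duality.  Now multiply
  \eqref{eq:Phi} by $\xi$.  Apply the first formula to the pairs
  $(L^s\xi,Q^s\xi)$ and the second to the pairs
  $(L^s\xi^{-1},Q^s\xi^{-1})$, for $s=1$ and $s=p$.
\end{proof}

\section{Two kinds of curves}\label{s:curves}
In this section, we show that the integers $\delta_s(\xi)$ can be
prescribed by the choice of $C$.  We then realize the polynomials
$m_{a,b}$ using Fermat quotients.

\subsection{Covers of $B$}
We build $C$ as a tower of double covers.

\begin{lemma}\label{lemma:tower}
  Let $M_1,\dots,M_t$ be line bundles of degree at least $3$ on $B$,
  not necessarily distinct.  There is a finite separable morphism
  $f:C\to B$, with $C$ smooth and connected, such that
  \[f_*\OO_C\cong\bigotimes_{i=1}^t(\OO\oplus M_i^{-1}).\]
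\end{lemma}

\begin{proof}
  For $t=0$, take $C=B$.  Suppose $C'\to B$ has been constructed for
  $M_1,\dots,M_{t-1}$.  Since $M_t$ is very ample, it has sections
  $\sigma$ and $\tau$ whose zeros are simple, disjoint from one
  another, and outside the branch locus of $C'\to B$.  In the total
  space of $M_t$ over $C'$, define $C$ by
  \[z^2=\sigma\tau\quad\text{if $p$ is odd},\qquad
    z^2+\sigma z=\sigma\tau\quad\text{if $p=2$}.\]
  At each point of $C'$, this equation is either \'etale or
  Eisenstein, and it is Eisenstein at the zeros of $\sigma$.  So $C$
  is smooth and connected, and $C\to C'$ is separable.  The direct
  image of $\OO_C$ on $C'$ is $\OO\oplus M_t^{-1}$, and the projection
  formula completes the induction.
\end{proof}

\begin{prop}\label{prop:prescribe}
  Let $\Xi\subset\Pic^0B$ be a finite subgroup of order prime to $e$,
  and let $u,v:\Xi\to\Z$ be any functions.  There is a finite cover
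  $C\to B$, with $C$ smooth and connected, such that
  \[\delta_1(\xi)=u(\xi)\quad\text{and}\quad\delta_p(\xi)=v(\xi)
    \quad\text{for all }\xi\in\Xi.\]
\end{prop}

\begin{proof}
  Let $C$ come from a list $M_1,\dots,M_t$ as in
  Lemma~\ref{lemma:tower}, and put $M_I=\prod_{i\in I}M_i$ for
  $I\subset\{1,\dots,t\}$.  For a line bundle $N$ on $B$,
  \[h^0(C,N)=\sum_Ih^0(B,NM_I^{-1}).\]
  On an elliptic curve, a nontrivial line bundle of degree $d$ has
  $h^0=\max(d,0)$, and the trivial bundle has $h^0=1$.  Since $L^s\xi$
  and $Q^s\xi$ have the same degree, it follows that
  \begin{equation}\label{eq:count}
    \delta_s(\xi)=\#\{I\mid M_I\cong L^s\xi\}
    -\#\{I\mid M_I\cong Q^s\xi\}.
  \end{equation}
  For $s\in\{1,p\}$, the bundle $\eta^s$ has order $e$ and so is not
  in $\Xi$.  Hence the $2|\Xi|$ bundles $L^s\xi$ and $Q^s\xi$ are
  pairwise non-isomorphic.

  We choose the list in two steps.  First, for each $\xi$, include
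  $u(\xi)$ copies of $L\xi$ if $u(\xi)\ge0$, and $-u(\xi)$ copies of
  $Q\xi$ otherwise.  For degree reasons, only singletons $I$
  contribute to \eqref{eq:count} when $s=1$.  So $\delta_1=u$.

  Second, consider the effect of appending $L^p\xi$ (resp.\ $Q^p\xi$)
  to the list.  Any $I$ containing the new index has
  $\deg M_I\ge\deg L^p$, with equality only for the singleton.  So
  $\delta_p(\xi)$ increases (resp.\ decreases) by one, while
  $\delta_1$ and the other values of $\delta_p$ on $\Xi$ do not
  change.  After finitely many such steps, $\delta_p=v$.
\end{proof}

\subsection{Fermat quotients}\label{ss:fermat}
For an odd prime $\ell\ne p$, let $Y_\ell$ be the curve with affine
equation $w^\ell=z(1-z)$.  It is a quotient of the Fermat curve of
degree $\ell$, and $\mu_\ell$ acts on it by scaling $w$.  The next
lemma is classical.  The division of the characters into two classes
is the one used by Pries and Ulmer \cite[\S6]{PU21} to describe the
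Dieudonn\'e module of $Y_\ell$.

\begin{lemma}\label{lemma:fermat}
  For the trivial character, $h_1(Y_\ell)=1+xy$.  For a nontrivial
  character $\chi$ of $\mu_\ell$, one of $h_\chi(Y_\ell)$ and
  $h_{\chi^{-1}}(Y_\ell)$ is $x$ and the other is $y$.
\end{lemma}

\begin{proof}
  The map $z$ is totally and tamely ramified over $0$, $1$, and
  $\infty$, so the genus is $(\ell-1)/2$.  The form $w^{-c}dz$ has
  order $\ell-1-c$ over $0$ and $1$, order $2c-\ell-1$ over $\infty$,
  and no poles elsewhere.  So the forms with $\ell/2<c<\ell$ are a
  basis of $H^0(\Omega^1)$.  Their characters include exactly one
  member of each pair $\{\chi,\chi^{-1}\}$ with $\chi\neq1$.  By Serre
  duality, the other members occur in $H^1(\OO)$.  The action on
  $H^0(\OO)$ and $H^1(\Omega^1)$ is trivial.
\end{proof}

Given $r\ge0$, choose distinct primes $\ell_1,\dots,\ell_r$ not
dividing $6p$, and put
\[Y=Y_{\ell_1}\times\cdots\times Y_{\ell_r}\quad\text{and}\quad
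  G=\mu_{\ell_1}\times\cdots\times\mu_{\ell_r}.\]
When $r=0$, $Y$ is a point and $G$ is trivial.  Suppose $a+b\le r$.
Take a character of type $x$ on each of the first $a$ factors of $G$,
a character of type $y$ on each of the next $b$, and the trivial
character on the rest.  By Lemma~\ref{lemma:fermat} and the K\"unneth
formula, their product $\chi_{a,b}$ satisfies
\begin{equation}\label{eq:mab}
  h_{\chi_{a,b}}(Y)=m_{a,b}\quad\text{and}\quad
  h_{\chi_{a,b}^{-1}}(Y)=m_{b,a}.
\end{equation}
In particular, the characters $\chi_{a,b}$ are distinct.

Group actions on products of curves were used to isolate Hodge types
by Schreieder \cite{Schr15}, in his work on the construction of
complex varieties with given Hodge numbers.

\section{Hodge numbers of dual abelian schemes: general case}
\label{s:general}
In this section, we prove the main theorem and deduce two corollaries.

\begin{thm}\label{thm:main}
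  Let $k$ be an algebraically closed field of any characteristic
  $p>0$, let $n\ge3$, and let $D$ be admissible in dimension $n$.
  There are derived equivalent smooth, projective, connected varieties
  $X$ and $X'$ of dimension $n$ over $k$ such that
  \[h(X)-h(X')=D.\]
  They may be taken to be dual abelian schemes of relative dimension
  two over a variety of dimension $n-2$.
\end{thm}

\begin{proof}
  Put $r=n-3$.  By Lemmas~\ref{lemma:factor} and
  \ref{lemma:generators}, there are integers $u_{a,b}$ and $v_{a,b}$
  with
  \[D=(1+y)(1-xy)\sum_{a+b\le r}
    \bigl(u_{a,b}U_{a,b}+v_{a,b}V_{a,b}\bigr).\]
  Let $Y$ and $G$ be as in Section~\ref{ss:fermat}.  The character
  group of $G$ is cyclic of order prime to $6p$.  Choose an
  isomorphism $\chi\mapsto\xi_\chi$ from it to a subgroup
  $\Xi\subset\Pic^0B$.  By Kummer theory, there is an \'etale
  $G$-torsor $\tilde B\to B$ whose structure sheaf has direct image
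  $\bigoplus_\chi\xi_\chi$, with $G$ acting on $\xi_\chi$ through
  $\chi^{-1}$.

  By Proposition~\ref{prop:prescribe}, we may choose $C\to B$ so that
  \[\bigl(\delta_1(\xi_\chi),\delta_p(\xi_\chi)\bigr)=
    \begin{cases}
      (u_{a,b},v_{a,b})&\text{if $\chi=\chi_{a,b}$,}\\
      (0,0)&\text{if $\chi$ is none of the $\chi_{a,b}$.}
    \end{cases}\]
  Put $\tilde C=C\times_B\tilde B$ and $S=(\tilde C\times Y)/G$, where
  $G$ acts diagonally.  The action is free, so $S$ is smooth and
  projective of dimension $r+1=n-2$.  It is connected because it is a
  fiber bundle over $C$ with fiber $Y$.  Define
  \[X=A\times_BS\quad\text{and}\quad X'=\hat A\times_BS.\]
  These are dual abelian schemes over $S$, so they are smooth and
  connected of dimension $n$.  They are projective because $A_1$ and
  $\hat A_1$ are finite over the projective varieties $A_0^{(p)}$ and
  $\hat A_0$.  They are derived equivalent by Theorem~\ref{thm:mukai}.

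  The variety $X$ is the quotient of $(A\times_B\tilde C)\times Y$ by
  a free action of $G$, and $|G|$ is prime to $p$.  So its Hodge
  cohomology is the $G$-invariant part of that of the product.  The
  $\chi^{-1}$-eigenspace of $H^j(A\times_B\tilde C,\Omega^i)$ is
  $H^j(A_C,\Omega^i\otimes\xi_\chi)$.  The same applies to $X'$, and
  the K\"unneth formula gives
  \[h(X)-h(X')=\sum_\chi
    \bigl(h(A_C;\xi_\chi)-h(\hat A_C;\xi_\chi)\bigr)\,h_\chi(Y).\]
  Substitute Proposition~\ref{prop:difference}, and replace $\chi$ by
  $\chi^{-1}$ in the terms involving $\xi_\chi^{-1}$.  The result is
  $(1+y)(1-xy)$ times
  \[\sum_\chi\Bigl(
    \delta_1(\xi_\chi)\bigl(y\,h_\chi(Y)-x^2\,h_{\chi^{-1}}(Y)\bigr)
    +\delta_p(\xi_\chi)\bigl(x\,h_\chi(Y)-xy\,h_{\chi^{-1}}(Y)\bigr)
    \Bigr).\]
  By \eqref{eq:mab} and the choice of $C$, this sum is
  $\sum(u_{a,b}U_{a,b}+v_{a,b}V_{a,b})$.  Hence $h(X)-h(X')=D$.
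\end{proof}

\begin{rem}
  The composite $\hat A_1\to\hat A_0\cong A_0\to A_1$ is a purely
  inseparable isogeny of degree $p^2$.  It induces a universal
  homeomorphism $X'\to X$.  So the two varieties also have the same
  \'etale fundamental group and the same \'etale cohomology.
\end{rem}

\begin{cor}\label{cor:linear}
  Let $n\ge3$.  Suppose a $\Q$-linear combination of the Hodge numbers
  is a derived invariant of $n$-dimensional varieties over $k$.  Then,
  modulo the relations $h^{i,j}=h^{n-i,n-j}$, it is a linear
  combination of $h^{0,0}$, the sums $\sum_{i-j=m}h^{i,j}$, and the
  $\chi(\Omega^i)$.
\end{cor}

\begin{proof}
  By Theorem~\ref{thm:main}, the linear form vanishes on all integer
  solutions of \eqref{eq:serre}--\eqref{eq:chi}, hence on all rational
  solutions.  So it lies in the span of the forms defining that
  system.
\end{proof}

\begin{cor}\label{cor:single}
  Let $n\ge4$ and $0\le i,j\le n$.  Then $h^{i,j}$ is a derived
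  invariant of $n$-dimensional varieties over $k$ if and only if
  $i,j\in\{0,n\}$.
\end{cor}

\begin{proof}
  The four corners are invariant by connectedness, Serre duality, and
  Theorem~\ref{thm:known}(1).  For any other $(i,j)$, we need an
  admissible $D$ with $d_{ij}\ne0$.  By symmetry, we may assume
  $1\le i+j\le n$.  For $1\le a+b\le n-2$, Lemma~\ref{lemma:factor}
  shows that
  \[D_{a,b}=(1+y-xy-xy^2)\bigl(x^ay^b-x^{n-1-a}y^{n-2-b}\bigr)\]
  is admissible.  Its lowest term is $x^ay^b$, which settles the case
  $i+j\le n-2$.

  When $a+b=n-2$, the parts of $D_{a,b}$ of total degrees $n-1$ and
  $n$ are
  \[x^ay^{b+1}-x^{b+1}y^a\quad\text{and}\quad
    -x^{a+1}y^{b+1}-x^{b+1}y^{a+1}.\]
  This settles the case $i+j=n-1$ with $i\ne j$ and the case $i+j=n$
  with $i,j\ge1$.  In the remaining case, $i=j=(n-1)/2$, so $n\ge5$
  and $i\ge2$.  Then $x^iy^i$ has coefficient $-1$ in $D_{i-1,i-1}$.
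\end{proof}

\section{Hodge numbers of dual abelian schemes: threefolds}
\label{s:three}
In this section, we take $n=3$.  Then $\Lambda_3$ has basis
$U_{0,0}=y-x^2$ and $V_{0,0}=x-xy$.  The coefficients $d_{ij}$ of the
admissible polynomial $(1+y)(1-xy)(uU_{0,0}+vV_{0,0})$ are as follows:
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|c|c|}
\hline
 &j=0&j=1&j=2&j=3\\ \hline
i=0&0&u&u&0\\ \hline
i=1&v&0&-u-v&-u\\ \hline
i=2&-u&-u-v&0&v\\ \hline
i=3&0&u&u&0\\ \hline
\end{array}
\end{equation}

\begin{thm}\label{thm:three}
  Let $k$ be an algebraically closed field of characteristic $p>0$.
  \begin{enumerate}
  \item For all $u,v\in\Z$, there are derived equivalent threefolds
    $X$ and $X'$ over $k$ for which $h^{i,j}(X)-h^{i,j}(X')$ is given
    by \eqref{eq:table}.
  \item If $p$ is odd, then for any derived equivalent threefolds $X$
    and $X'$ over $k$, the differences $h^{i,j}(X)-h^{i,j}(X')$ are
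    given by \eqref{eq:table} for some $u,v\in\Z$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Part (1) is Theorem~\ref{thm:main} for $n=3$.  In part (2), the
  differences satisfy \eqref{eq:serre} by connectedness and Serre
  duality.  They satisfy \eqref{eq:hh} and \eqref{eq:chi} by
  Theorem~\ref{thm:known}, since $3\le p$.  Now apply
  Lemma~\ref{lemma:factor}.
\end{proof}

\subsection{Examples}
Let $C\to B$ be the double cover that Lemma~\ref{lemma:tower} attaches
to a single line bundle $M$.  Its genus is $g=1+\deg M$.  Put $X=A_C$
and $X'=\hat A_C$.  By \eqref{eq:abelian}, \eqref{eq:split}, and
Lemma~\ref{lemma:lie},
\[h^{0,1}(X)=g+h^0(C,L),\quad h^{1,0}(X)=g+h^0(C,L^p),\quad
  h^0(X,T_X)=h^0(C,Q).\]
The formulas for $X'$ are obtained by exchanging $L$ and $Q$.
\begin{enumerate}
\item If $M=L$, then $(u,v)=(1,0)$.  We have $h^{0,1}(X)=6p+2$ and
  $h^{0,1}(X')=6p+1$.  The spaces of vector fields on $X$ and $X'$
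  have dimensions $3p$ and $3p+1$.
\item If $M=L^p$, then $(u,v)=(0,1)$.  We have $h^{1,0}(X)=6p^2+2$ and
  $h^{1,0}(X')=6p^2+1$.
\end{enumerate}
In characteristic zero, the numbers of independent $1$-forms and of
independent vector fields are derived invariants \cite{PS11}.  These
two examples show that neither is a derived invariant of threefolds in
any positive characteristic.

\begin{thebibliography}{BBM82}

\bibitem[AdB23]{AdB23}
N.~Addington and D.~Bragg, \emph{Hodge numbers are not derived
invariants in positive characteristic}, with an appendix by A.~Petrov,
Math. Ann. \textbf{387} (2023), 847--878.

\bibitem[AnB22]{AnB22}
B.~Antieau and D.~Bragg, \emph{Derived invariants from topological
Hochschild homology}, Algebr. Geom. \textbf{9} (2022), 364--399.

\bibitem[AV20]{AV20}
B.~Antieau and G.~Vezzosi, \emph{A remark on the
Hochschild--Kostant--Rosenberg theorem in characteristic $p$},
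Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020),
1135--1145.

\bibitem[BBM82]{BBM82}
P.~Berthelot, L.~Breen, and W.~Messing, \emph{Th\'eorie de Dieudonn\'e
cristalline II}, Lecture Notes in Math., vol.~930, Springer, 1982.

\bibitem[Huy06]{Huy06}
D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry},
Oxford University Press, 2006.

\bibitem[MB81]{MB81}
L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\mathbb{P}^1$. II. Exemples}, Ast\'erisque
\textbf{86} (1981), 125--140.

\bibitem[Muk87]{Muk87}
S.~Mukai, \emph{Fourier functor and its application to the moduli of
bundles on an abelian variety}, Algebraic geometry, Sendai, 1985,
Adv. Stud. Pure Math., vol.~10, North-Holland, 1987, pp.~515--550.

\bibitem[Orl03]{Orl03}
D.~Orlov, \emph{Derived categories of coherent sheaves and
equivalences between them}, Russian Math. Surveys \textbf{58} (2003),
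511--591.

\bibitem[PS11]{PS11}
M.~Popa and C.~Schnell, \emph{Derived invariance of the number of
holomorphic $1$-forms and vector fields}, Ann. Sci. \'Ec. Norm.
Sup\'er. (4) \textbf{44} (2011), 527--536.

\bibitem[PU21]{PU21}
R.~Pries and D.~Ulmer, \emph{On $BT_1$ group schemes and Fermat
curves}, New York J. Math. \textbf{27} (2021), 705--739.

\bibitem[RS22]{RS22}
D.~R\"ossler and S.~Schr\"oer, \emph{Moret-Bailly families and
non-liftable schemes}, Algebr. Geom. \textbf{9} (2022), 93--121.

\bibitem[Sch12]{Sch12}
C.~Schnell, \emph{The fundamental group is not a derived invariant},
Derived categories in algebraic geometry, EMS Ser. Congr. Rep.,
Eur. Math. Soc., 2012, pp.~279--285.

\bibitem[Schr15]{Schr15}
S.~Schreieder, \emph{On the construction problem for Hodge numbers},
Geom. Topol. \textbf{19} (2015), 295--342.

\bibitem[SGA3]{SGA3}
M.~Demazure and A.~Grothendieck (eds.), \emph{Sch\'emas en groupes I},
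Lecture Notes in Math., vol.~151, Springer, 1970.

\end{thebibliography}
\end{document}
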